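\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Ha}{\operatorname{Ha}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rE}{\mathscr{E}}
\newcommand{\rM}{\mathscr{M}}
\newcommand{\rC}{\mathscr{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Coleman power series on Lubin-Tate space]{Coleman power series on Lubin-Tate space and Iwasawa cohomology for ring class towers}
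\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11S31, 11R23, 14L05}
\keywords{Coleman power series, Lubin-Tate space, Coates-Wiles homomorphism, Igusa tower, explicit reciprocity law, anticyclotomic Iwasawa theory}

\begin{document}

\begin{abstract}
Let $L/F$ be any extension of $p$-adic fields of degree $h\geq 2$ and let $\Psi_\infty$ be the ring class tower inside a Lubin-Tate extension of $L$. The basic example is the anticyclotomic tower of $\mathbb{Q}_{p^2}$. We construct Coleman power series for $\Psi_\infty$. They are modular forms on the Lubin-Tate deformation space of height $h$, they are evaluated at CM points, and they are characterized by the Hecke relation of an Eisenstein series. Frobenius acts on them through the norm residue symbol. If the residue field of $F$ has more than two elements, we also identify the Iwasawa cohomology over $\Psi_\infty$ of the dual Tate module in terms of the module of all Eisenstein forms of weight one. The isomorphism is a deformation of the first Coates-Wiles homomorphism. For $L=\mathbb{Q}_{p^2}$ and odd $p$ it immediately yields the decomposition of local units conjectured by Rubin.
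\end{abstract}

\maketitle

\section{Introduction}

Local Iwasawa theory becomes explicit when norm-coherent sequences can be replaced by power series. Coleman \cite{Col} achieved this for the division fields $L_n$ of a Lubin-Tate group $LT$ over a $p$-adic field $L$: every element of $\varprojlim_n L_n^\times$ consists of the values at torsion points of a single Laurent series. The Coates-Wiles homomorphisms \cite{CW} and Wiles's reciprocity law \cite{Wi} are expressed through the logarithmic derivatives of this series. Schneider and Venjakob (\cite{SV} Thms.\ 5.13 and 6.2) gave the cohomological form of the theory. In particular they showed that the logarithmic derivative identifies $H^1_{Iw}(L_\infty,T^*(1))$, where $T$ is the Tate module of $LT$, with the $\psi$-invariants in a ring of Laurent series.

Now fix a subfield $F\subset L$ with ring of integers $o$, prime element $\pi$ and residue cardinality $q$, and suppose that $h:=[L:F]\geq 2$. The fixed fields $\Psi_n:=L_n^{o^\times}$ form the ring class tower of $L/F$. Such towers govern the arithmetic of Heegner points and of CM elliptic curves at nonsplit primes. One cannot simply repeat Coleman's construction for them. Already for the anticyclotomic $\mathbb{Z}_p$-extension of $\mathbb{Q}_{p^2}$, Berger \cite{Be} has shown that the field of norms has no lift of finite height, so that there is no substitute for the power series $[\pi_L](Z)$. The basic structural statement in this example, Rubin's conjecture \cite{Ru}, remained open until the work of Burungale, Kobayashi and Ota \cite{BKO}.

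We show that a Coleman theory nevertheless exists for every $L/F$. The formal group has to be replaced by the deformation space $\mathrm{Spf}(R)$ of its reduction, viewed as a formal $o$-module of height $h$, and the norm operator has to be replaced by a Hecke correspondence. For a modular form $f$ on this space and a finite submodule $C$ of a deformation $G$, let $f[C]$ denote the pullback to $G$ of the value of $f$ at $G/C$. We call $f$ a multiplicative, resp.\ additive, Eisenstein form if
\begin{equation*}
 \prod_{C\subset V} f[C]=f^q\cdot f[V],\qquad\text{resp.}\qquad \sum_{C\subset V} f[C]=qf+f[V],
\end{equation*}
for every plane $V$ of $\pi$-torsion points, where $C$ runs over the lines in $V$. For $F=\mathbb{Q}_p$, $p$ odd, and $h=2$ the models are the discriminant $\Delta$ and the classical Eisenstein series.

Let $t=(t_n)$ generate $T$ and put $C_n:=o\,t_n$. Our first main result, Thm.\ \ref{Coleman}, is the exact sequence
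\begin{equation*}
 1\longrightarrow o^\times\longrightarrow \rM_L\xrightarrow{\ f\,\mapsto\,(f[C_n]/f[\pi C_n])_n\ }\varprojlim_n\Psi_n^\times\longrightarrow 1 .
\end{equation*}
Here $\rM_L$ is the group of those multiplicative Eisenstein forms over the completed maximal unramified extension on which Frobenius acts by a scalar in $o^\times$. This scalar turns out to be the inverse of the norm residue symbol of the sequence. The group $\Gal(\Psi_\infty/L)$ may have any dimension, and $L/F$ may be arbitrarily ramified.

The second main result, Thm.\ \ref{Iwasawa}, assumes $q>2$. It is an isomorphism
\begin{equation*}
 H^1_{Iw}(\Psi_\infty,T^*(1))\xrightarrow{\ \cong\ }\rE\otimes_o T^*,
\end{equation*}
where $\rE$ is the module of \emph{all} additive Eisenstein forms of weight one. In concrete terms, the integral linear forms on the group of points $LT(\Psi_\infty)$ are precisely the $o_L$-linear combinations of the maps
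\begin{equation*}
 y\longmapsto \pi_L^{-n}\Tr_{\Psi_n/L}\big(\log_{LT}(y)\,(f[C_n]-f[\pi C_n])\big)\qquad\text{with } f\in\rE .
\end{equation*}

In section \ref{sec:Coleman} we spread out Coleman series over the deformation space. This step is due to Ando \cite{An} (see also \cite{Zh}), who constructed norm-coherent coordinates for use in homotopy theory. We include a short proof in the generality we need. Leading coefficients and logarithmic derivatives of these series are Eisenstein forms. The new point is the converse, Thm.\ \ref{converse}, that there are no others. To prove it we show in section \ref{sec:Eisenstein} that Eisenstein forms are controlled by their restriction to the one dimensional stratum of the special fibre. We do this by dividing by Hasse invariants, as in the Serre-Katz theory of modular forms modulo $p$. In section \ref{sec:Igusa} we show that on this stratum the Hecke relation becomes invariance under the Cartier operator. This allows us to apply local class field theory to the Igusa tower over the stratum, a tower studied by Gross \cite{Gr1}. The two main results follow in sections \ref{sec:rec} and \ref{sec:Iw}.

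For $h=2$ the groups $LT/C_n$ are Gross's quasi-canonical liftings \cite{Gr2}. They were used in \cite{BKO} to construct local points, and that paper is the closest earlier work known to us. In section \ref{sec:Rubin} we deduce Rubin's conjecture for odd $p$ from Thm.\ \ref{Iwasawa} in a few lines. The statement is known (\cite{BKO}, \cite{YZ}; see also \cite{BKNO} for rank two representations and \cite{BK} for $p=2$). We include it because the proof is purely local and explains the two signs.

Our results are narrower than those of \cite{SV} in two respects. We treat only the coefficients $\mathbb{G}_m$ and $T^*(1)$, the latter only for $q>2$. And although the higher Coates-Wiles homomorphisms also deform to Eisenstein forms, we do not determine their images.

\section*{Notation}

Let $\mathbb{Q}_p\subseteq F\subset L$ be finite extensions with $h=[L:F]\geq2$. We write $o$, $\pi$, $k_F$, resp.\ $o_L$, $\pi_L$, $k_L$, for the ring of integers, a prime element and the residue field of $F$, resp.\ $L$. We put $q:=|k_F|$ and $\Delta:=\mu_{q-1}\subseteq o^\times$.

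Let $LT$ be a Lubin-Tate group for $\pi_L$, with coordinate $Z$ and logarithm $\log_{LT}$. We fix a generator $t=(t_n)_{n\geq1}$ of its Tate module $T$ and let $t^*$ be the dual generator of $T^*:=\Hom_{o_L}(T,o_L)$. Put $L_n:=L(t_n)$, $L_\infty:=\bigcup_nL_n$ and $\Gamma_L:=\Gal(L_\infty/L)$. The inverse of the Lubin-Tate character $\chi_{LT}:\Gamma_L\xrightarrow{\cong}o_L^\times$ is written $a\mapsto s_a$. For $1\leq n\leq\infty$ let $\Psi_n\subseteq L_n$ be the fixed field of $\{s_a:a\in o^\times\}$. The group $\Gal(L_n/\Psi_n)$ permutes the generators of the cyclic $o$-module $C_n:=o\,t_n$ simply transitively.

For a $p$-adic field $K$ let $\breve K$ be the completion of its maximal unramified extension. By $\sigma_L$ we denote the arithmetic Frobenius of $\overline{k}_L/k_L$ as well as of $\breve L_n/L_n$. Reciprocity maps send prime elements to arithmetic Frobenius elements.

Throughout, $k$ is either $k_L$ or $\overline{k}_L$, and $H$ is the reduction of $LT$, considered as a formal $o$-module of height $h$ over $k$. We put $U:=1+Zk[[Z]]$. The group $o^\times$ acts on $k((Z))^\times$ by $u\mapsto u\circ[a]$.

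\section{Coleman power series in families}\label{sec:Coleman}

In the following $A$ denotes a complete noetherian local $o$-algebra with maximal ideal $\fm_A\ni\pi$ and perfect residue field $k_A$. Formal $o$-modules are one dimensional and come with a coordinate $Z$. A \emph{rigidification} of a formal $o$-module $G$ over $A$ consists of a $k_F$-embedding $i:k\to k_A$ and an isomorphism $\alpha:G\otimes_Ak_A\to H\otimes_{k,i}k_A$. A \emph{deformation} is a formal $o$-module with a rigidification. It is important that $i$ is allowed to vary.

By \cite{LT} and \cite{Dr} \S4 there is a universal deformation $\bG$ over $R=W[[u_1,\ldots,u_{h-1}]]$, where $W$ is the complete unramified extension of $o$ with residue field $k$. This means that every deformation is uniquely isomorphic to the base change of $\bG$ along a unique local homomorphism of $o$-algebras $R\to A$. Putting $I_j:=(\pi,u_1,\ldots,u_{j-1})$ we may choose the parameters in such a way that
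\begin{equation}\label{f:parameters}
 [\pi]_{\bG}(Z)\equiv u_jZ^{q^j} \bmod (I_j,Z^{q^j+1})\qquad\text{for }1\leq j\leq h-1 .
\end{equation}
For $k=\overline{k}_L$ we take the base change of the universal deformation for $k_L$. Then $\sigma_L$ acts on $R$ through $W$.

An isogeny $\phi:G\to G'$ is a homomorphism with nonzero reduction. This reduction is the composite of a relative Frobenius $Z\mapsto Z^{q^n}$ and an isomorphism, and $n$ is called the height of $\phi$. An isogeny between deformations is \emph{compatible} if $i'(x)=i(x)^{q^n}$ and if the rigidifications identify the reduction of $\phi$ with the relative Frobenius of $H\otimes_{k,i}k_A$. Composites of compatible isogenies are compatible. Given any isogeny, a rigidification of the source or of the target determines a unique rigidification of the other for which the isogeny is compatible. We always rigidify in this way. Two examples will occur.
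\begin{itemize}
\item[--] If $\pi A=0$, let $G^{(q)}$ be the base change of the deformation $G$ along $x\mapsto x^q$. Then $Z^q:G\to G^{(q)}$ is compatible.
\item[--] If $A$ is a domain and $C\subset G(\fm_A)$ is a finite $o$-submodule, then $\phi_C(Z):=\prod_{c\in C}(Z+_Gc)$ is an isogeny onto a formal $o$-module $G/C$ (\cite{Lu}, \cite{Dr} \S4). We put $d_C:=\phi_C'(0)=\prod_{c\neq0}c$. For $B\subseteq C$ we have $\phi_C=\phi_{\phi_B(C)}\circ\phi_B$.
\end{itemize}

Let $K(G):=Z^{\mathbb{Z}}\cdot A[[Z]]^\times$. We say that $g\in K(G)$ \emph{lifts} $u\in k((Z))^\times$ if the rigidification identifies the reduction of $g$ with $u$. For an isogeny $\phi:G\to G'$ of height $n$ put $Y:=\phi(Z)$. Weierstrass preparation shows that $A[[Z]]$ is free of rank $q^n$ over $A[[Y]]$ and that the norm of $Z$ is $Y$ times a unit. So we have a norm map $N_\phi:K(G)\to K(G')$. It is transitive, it commutes with base change, and
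\begin{equation}\label{f:norm}
 (N_{\phi_C}g)(\phi_C(Z))=\prod_{c\in C}g(Z+_Gc).
\end{equation}

\begin{remark}\label{norm}
\begin{itemize}
\item[i.] If $\phi$ is compatible and $g$ lifts $u$, then $N_\phi g$ lifts $u$.
\item[ii.] If $\phi$ has positive height, then $N_\phi(1+\fm_A^rA[[Z]])\subseteq1+\fm_A^{r+1}A[[Y]]$ for any $r\geq1$.
\end{itemize}
\end{remark}
\begin{proof}
Modulo $\fm_A$ the extension is purely inseparable of degree $q^n$. Hence the norm becomes the $q^n$th power map, which gives i. For $n\geq 1$ the trace becomes zero. Since $N_\phi(1+x)\equiv1+\Tr(x)\bmod\fm_A^{2r}$ for $x\in\fm_A^rA[[Z]]$, we obtain ii.
\end{proof}

\begin{proposition}[after Ando]\label{Ando}
For every deformation $G$ there is a homomorphism $k((Z))^\times\to K(G)$, $u\mapsto u_G$, with the following properties:
\begin{itemize}
\item[i.] $u_G$ lifts $u$, and its formation commutes with base change;
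\item[ii.] $N_\phi(u_G)=u_{G'}$ for any compatible isogeny $\phi:G\to G'$;
\item[iii.] $(u\circ[a])_G=u_G\circ[a]$ for any $a\in o^\times$;
\item[iv.] if $u$ tends to $1$ in $U$, then $u_G$ tends to $1$ in the $(\fm_A,Z)$-adic topology.
\end{itemize}
\end{proposition}
\begin{proof}
Let $G\langle n\rangle$ be $G$ with the rigidification for which $[\pi^n]:G\langle n\rangle\to G$ is compatible. Choose a lift $g_n\in K(G\langle n\rangle)$ of $u$. By Remark \ref{norm}.ii the element $N_{[\pi^n]}(g_n)$ is independent of this choice up to a factor in $1+\fm_A^{n+1}A[[Z]]$. By Remark \ref{norm}.i one possible choice is $N_{[\pi]}(g_{n+1})$. Hence
\begin{equation*}
 u_G:=\lim_nN_{[\pi^n]}(g_n)
\end{equation*}
exists and is independent of all choices. Multiplicativity, i.\ and iii.\ follow at once.

A compatible $\phi$ commutes with $[\pi^n]$ and is therefore also compatible as an isogeny $G\langle n\rangle\to G'\langle n\rangle$. So we may compute $u_{G'}$ with the lifts $N_\phi(g_n)$, and ii.\ follows from the transitivity of norms.

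For iv.\ fix $n$ and put $Y:=[\pi^n](Z)$. A large power of $Z$ lies in $(\fm_A,Y)^{n+1}A[[Z]]$. For $u$ close to $1$ we may therefore take $g_n\equiv1$ modulo this ideal, and then $u_G\equiv1\bmod(\fm_A,Z)^{n+1}$.
\end{proof}

We need Coleman's interpolation theorem in a form which also applies in characteristic $p$. The argument is the usual one from the theory of the field of norms (\cite{Col}, \cite{Win}).

\begin{proposition}\label{interpolation}
Let $A$ be a discrete valuation ring with field of fractions $K$, and let $G$ be a deformation over $A$ for which $i$ is bijective. Let $\varpi:G\to G$ be an isogeny of positive height and let $P_1,P_2,\ldots$ be points of $G$ over $\overline{K}$ with $\varpi(P_{n+1})=P_n$. Put $K_n:=K(P_n)$ and suppose that $K_1/K$ is totally ramified with prime element $P_1$. Let $G_{(n)}$ be $G$ with the rigidification for which $\varpi^{n-1}:G_{(n)}\to G$ is compatible. Then
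\begin{align*}
 k((Z))^\times&\xrightarrow{\ \cong\ }\varprojlim_nK_n^\times\\
 u&\longmapsto(u_{G_{(n)}}(P_n))_n
\end{align*}
is an isomorphism. If $u_{G_{(n)}}(P_n)=1$, then $u\in1+Z^{[K_n:K]}k[[Z]]$.
\end{proposition}
\begin{proof}
Inductively, $\varpi(Z)-P_n$ is a unit times an Eisenstein polynomial over $K_n$. So $K_n/K$ is totally ramified with prime element $P_n$, its degree $e_n$ tends to infinity, and $N_{K_{n+1}/K_n}(g(P_{n+1}))=(N_\varpi g)(P_n)$. By Prop.\ \ref{Ando}.ii the map is well defined.

Put $U_n:=1+\fm_Ao_{K_n}$. By Remark \ref{norm}.ii the norm maps $U_{n+r}$ into $1+\fm_A^{r+1}o_{K_n}$. Hence $\varprojlim K_n^\times\to\varprojlim K_n^\times/U_n$ is injective. On the other hand $o_{K_n}/\fm_Ao_{K_n}=k_A[[Z]]/(Z^{e_n})$, and $u_{G_{(n)}}$ lifts $u$. Hence $k((Z))^\times\to K_n^\times/U_n$ is surjective with kernel $1+Z^{e_n}k[[Z]]$. It follows that the composite $k((Z))^\times\to\varprojlim K_n^\times\to\varprojlim K_n^\times/U_n$ is bijective. Both assertions follow.
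\end{proof}

For $k=k_L$, $G=LT$, $\varpi=[\pi_L]$ and $P_n=t_n$ all $G_{(n)}$ are equal to $LT$, and $u_{LT}$ is the usual Coleman series. In this case we identify $k_L((Z))^\times=\varprojlim_nL_n^\times$.

\section{Eisenstein forms}\label{sec:Eisenstein}

A \emph{form of weight} $w\in\mathbb{Z}$ is a rule which attaches to each deformation $G$ over $A$ an element $f(G)\in A$. It has to commute with base change and to satisfy $f(G)=\phi'(0)^wf(G')$ for any isomorphism of deformations $\phi:G\to G'$. Once the weight is given we identify $f$ with the element $f(\bG)\in R$, which is arbitrary. If $A$ is a domain and $C\subset G(\fm_A)$ is a finite submodule, we put
\begin{equation*}
 f_G[C]:=d_C^{\,w}f(G/C)\in\mathrm{Frac}(A).
\end{equation*}
We omit $G$ when it is clear, and then write $f$ for $f_G[0]=f(G)$. For $B\subseteq C$ we have
\begin{equation}\label{f:trans}
 f_G[C]=d_B^{\,w}\,f_{G/B}[\phi_B(C)].
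\end{equation}

Let $S$ be the domain obtained by adjoining to $R$ the $\pi$-torsion points of $\bG$ in an algebraic closure of $\mathrm{Frac}(R)$. It is finite over $R$, hence complete local. These points form a $k_F$-vector space $\bV$ of dimension $h$, and
\begin{equation}\label{f:factor}
 [\pi]_{\bG}(Z)=\text{unit}\cdot\prod_{Q\in\bV}(Z-Q).
\end{equation}

\begin{definition}
We let $\rM$ be the group of all forms $f\in R^\times$, of any weight, such that
\begin{equation}\label{f:mult}
 \prod_{C\subset V}f[C]=f^q\cdot f[V]
\end{equation}
for every plane $V\subseteq\bV$, where $C$ runs over the $q+1$ lines in $V$. We let $\rE$ be the $o$-module of all forms $f$ of weight one such that, for every plane $V\subseteq\bV$,
\begin{equation}\label{f:add}
 \sum_{C\subset V}f[C]=qf+f[V].
\end{equation}
\end{definition}

The constants $o^\times$ lie in $\rM$. The submodule $\rE$ is closed in $R$, and $\rE\cap\pi R=\pi\rE$. In general $\rE$ has no reason to be a $W$-module, since $f\mapsto f[C]$ is only semilinear.

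For $u\in k((Z))^\times$ let $\ell(u)(G)$ be the leading coefficient of $u_G$. Then $\ell(u)$ is an invertible form whose weight is the valuation $v(u)$. For $u\in U$ let
\begin{equation*}
 e(u)(G):=u_G'(0)/u_G(0).
\end{equation*}
This is a form of weight one, and $u\mapsto e(u)(LT)$ is the first Coates-Wiles homomorphism. Prop.\ \ref{Ando} shows that $\ell$ and $e$ are continuous homomorphisms and that
\begin{equation}\label{f:central}
 \ell(u\circ[a])=a^{v(u)}\ell(u)\qquad\text{and}\qquad e(u\circ[a])=a\,e(u)\qquad\text{for }a\in o^\times .
\end{equation}
The group $\Aut(H)\supseteq o_L^\times\cong\Gamma_L$ acts on $k((Z))$ by substitution and on forms by changing $\alpha$. Both $\ell$ and $e$ are equivariant by construction.

We write $\mu_G(Z)dZ$ for the invariant differential on $G$ with $\mu_G(0)=1$, and $\partial:=\mu_G^{-1}\frac{d}{dZ}$.

\begin{lemma}\label{values}
For any deformation $G$ over a domain $A$ and any finite submodule $C\subset G(\fm_A)$ we have
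\begin{equation*}
 \ell(u)[C]=\ell(u)\prod_{0\neq c\in C}u_G(c)\qquad\text{and}\qquad e(u)[C]=e(u)+\sum_{0\neq c\in C}\frac{\partial u_G}{u_G}(c).
\end{equation*}
In particular $\ell(u)\in\rM$ and $e(u)\in\rE$.
\end{lemma}
\begin{proof}
By Prop.\ \ref{Ando}.ii and \eqref{f:norm} we have $u_{G/C}(\phi_C(Z))=\prod_{c\in C}u_G(Z+_Gc)$. Compare leading coefficients, resp.\ logarithmic derivatives, at $Z=0$. The last assertion holds because each nonzero point of a plane lies on exactly one line.
\end{proof}

We now restrict forms to the strata $R_j:=R/I_j$, $1\leq j\leq h$. By going-up we find prime ideals $\fP_1\subset\ldots\subset\fP_h$ of $S$ above $I_1\subset\ldots\subset I_h$. Let $G_j$ be the reduction of $\bG$ to $S_j:=S/\fP_j$. By \eqref{f:parameters} and \eqref{f:factor} the subspace $\bV_j:=\bV\cap\fP_j$ has dimension $j$, and $\bV/\bV_j$ is the space of all $\pi$-torsion points of $G_j$. For $1\leq j\leq h-1$ we put
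\begin{equation*}
 B_j:=\bV_{j+1}/\bV_j\qquad\text{and}\qquad O_j:=\text{the localization of $S_j$ at $\fP_{j+1}$}.
\end{equation*}
For a subspace $C\subseteq\bV/\bV_j$ the element $d_C$ is a unit in $O_j$ if and only if $B_j\not\subseteq C$. Modulo $\fP_{j+1}$ the isogeny $\phi_{B_j}$ becomes $Z^q$, so that $G_j/B_j$ becomes $G_{j+1}^{(q)}$.

Compare leading terms in $\phi_C\circ[\pi]=[\pi]\circ\phi_C$. This shows that on $G_j/C$ the series $[\pi](Z)$ begins with $d_C^{1-q^j}u_jZ^{q^j}$. Hence the classifying map of $G_j/C$ factors through $R_j$. So $f[C]=f_{G_j}[C]$ is defined for any $f\in R_j$ of a given weight. Moreover the Hasse invariant $\Ha_j$, by which we mean $u_j\in R_j$ with the weight $q^j-1$, satisfies
\begin{equation}\label{f:Hasse}
 \Ha_j[C]=\Ha_j .
\end{equation}

\begin{lemma}\label{invariant}
Let $1\leq j\leq h-1$, and let $f\in R_j$ be nonzero of weight $w$ with $f[B_j]=f$. We have:
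\begin{itemize}
\item[i.] $w=m(q^j-1)$, where $u_j^m$ is the exact power of $u_j$ dividing $f$; in particular $w\geq0$;
\item[ii.] if $w=0$, then $f\in k_F$.
\end{itemize}
\end{lemma}
\begin{proof}
i. By \eqref{f:Hasse} we may divide by $\Ha_j^m$ and assume $m=0$. Then $f$ is a unit in $O_j$. So is $f(G_j/B_j)$, since it is congruent to $f^q$ modulo $\fP_{j+1}$. But $f=d_{B_j}^{\,w}f(G_j/B_j)$, and $d_{B_j}$ is not a unit. Hence $w=0$.

ii. Here $f=f(G_j/B_j)\equiv f^q\bmod\fP_{j+1}$, so $u_j$ divides $g:=f^q-f$. The form $g$ has weight zero and satisfies $g[B_j]=g$. By i.\ it must vanish.
\end{proof}

\begin{lemma}\label{pole}
Let $1\leq j\leq h-2$ and $V:=\bV_{j+2}/\bV_j$. If $g\in R_j$ has weight $w<0$ and is not divisible by $u_j$, then $g[V]-g[B_j]\notin O_j$.
\end{lemma}
\begin{proof}
Suppose the contrary and write $B:=B_j$. By \eqref{f:trans} the element
\begin{equation*}
 d_B^{-w}(g[V]-g[B])=g_{G_j/B}[\phi_B(V)]-g(G_j/B)
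\end{equation*}
then lies in the maximal ideal of $O_j$. Modulo this ideal the pair $(G_j/B,\phi_B(V))$ becomes the base change of $(G_{j+1},B_{j+1})$ along $x\mapsto x^q$. So the image $\bar g\neq0$ of $g$ in $R_{j+1}$ satisfies $(\bar g[B_{j+1}]-\bar g)^q=0$. This contradicts Lemma \ref{invariant}.i.
\end{proof}

\begin{proposition}\label{rigidity}
\begin{itemize}
\item[i.] If $f\in\rM$ satisfies $f[B_{h-1}]=f$ on $G_{h-1}$, then $f\in o^\times$.
\item[ii.] Let $q>2$. If $f\in\rE$ satisfies $f[B_{h-1}]=f$ on $G_{h-1}$, then $f\in\pi\rE$.
\end{itemize}
\end{proposition}
\begin{proof}
Any plane in $\bV/\bV_j$ is the isomorphic image of a plane in $\bV$. Therefore \eqref{f:add}, and \eqref{f:mult} in weight zero, also hold on $G_j$.

ii. Since $q^{h-1}-1>1$, Lemma \ref{invariant}.i shows that $f=0$ in $R_{h-1}$. Suppose that $f\neq0$ in $R_1$, and let $j\leq h-2$ be maximal with $f\neq0$ in $R_j$. In $R_j$ we then have $f=\Ha_j^mg$ with $m\geq1$ and $u_j\nmid g$. The weight $1-m(q^j-1)$ of $g$ is negative. By \eqref{f:Hasse} the form $g$ also satisfies \eqref{f:add} on $G_j$. For $V=\bV_{j+2}/\bV_j$ this gives
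\begin{equation*}
 g[V]-g[B_j]=\sum_{C\subset V,\ C\neq B_j}(g[C]-g)\in O_j ,
\end{equation*}
which contradicts Lemma \ref{pole}.

i. By Lemma \ref{invariant} the weight of $f$ is zero and its image in $R_{h-1}$ lies in $k_F^\times$. After dividing by an element of $o^\times$ we have $f=1$ in $R_{h-1}$. Suppose that $f\neq1$ in $R_1$, and let $j\leq h-2$ be maximal with $f\neq1$ in $R_j$. In $R_j$ write $f=1+\Ha_j^mg$ with $m\geq1$ and $u_j\nmid g$. Again $g$ has negative weight. With $V$ as before, \eqref{f:mult} gives
\begin{equation*}
 \frac{f[V]}{f[B_j]}=\prod_{C\subset V,\ C\neq B_j}\frac{1+u_j^mg[C]}{1+u_j^mg}\in1+u_j^mO_j .
\end{equation*}
Hence $u_j^m(g[V]-g[B_j])=f[V]-f[B_j]\in u_j^mO_j$, again contradicting Lemma \ref{pole}.

We now know that $f=1+\pi^mg$ for some $m\geq1$ and some $g\in R$ of weight zero. By \eqref{f:mult} the form $g$ satisfies \eqref{f:add} modulo $\pi S$. We take $V=\bV_2$ and reduce modulo $\fP_1$. The $q$ lines different from $\bV_1$ all reduce to $B_1$, so their contributions add up to zero. The terms $g[\bV_1]$ and $g[\bV_2]$ reduce to $g^q$ and $g[B_1]^q$, respectively. Hence $g[B_1]=g$ on $G_1$, and Lemma \ref{invariant}.ii gives $g\in o+\pi R$. Dividing $f$ by an element of $1+\pi^mo$ we may therefore replace $m$ by $m+1$. In the limit we obtain $f\in o^\times$.
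\end{proof}

\section{The Igusa tower}\label{sec:Igusa}

In this section $G$ denotes the reduction of $\bG$ to $R_{h-1}=k[[u_{h-1}]]$, and $E:=k((u_{h-1}))$. We abbreviate $B:=B_{h-1}$ and $\mu:=\mu_G$. Choose $0\neq P=P_1\in B$ and points $P_n$ with $[\pi](P_{n+1})=P_n$, and put $E_n:=E(P_n)$.

The $\pi^n$-torsion points of $G$ over $\overline{E}$ form the cyclic module $oP_n\cong o/\pi^no$. Its generators are the zeros of $\Theta([\pi^{n-1}](Z))$, where $\Theta(Z):=[\pi](Z)/Z^{q^{h-1}}$. This series has constant term $u_{h-1}$, so it is a unit times an Eisenstein polynomial, of degree $q^{(h-1)n}|(o/\pi^no)^\times|$. We conclude:
\begin{itemize}
\item[--] $E_n/E$ is normal and totally ramified with prime element $P_n$.
\item[--] Its automorphism group is $(o/\pi^no)^\times$, acting by $s_a(P_n)=[a](P_n)$.
\item[--] Its maximal separable subextension $E_n^s$ is the field of $q^{(h-1)n}$th powers in $E_n$. In particular every element of $E$ is a $q$th power in $E_1$.
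\end{itemize}
Prop.\ \ref{interpolation} provides an $o^\times$-equivariant isomorphism
\begin{equation}\label{f:Igusa}
 k((Z))^\times\xrightarrow{\ \cong\ }\varprojlim_nE_n^\times
\end{equation}
whose first component is $u\mapsto u_G(P)$.

Let $\Omega^1:=E_1\,dP$. The $q$-Cartier operator on $\Omega^1$ is given by
\begin{equation}\label{f:Cartier}
 \rC\Big(\sum_nc_nP^n\frac{dP}{P}\Big)=\sum_nc_{qn}^{1/q}P^n\frac{dP}{P}
\end{equation}
whenever the $c_n$ are $q$th powers in $o_{E_1}$. By Cartier's theorem $d\log$ identifies $E_1^\times/E_1^{\times p}$ with the fixed points of the $p$-Cartier operator. Galois descent for $k_F/\mathbb{F}_p$ then gives
\begin{equation}\label{f:dlog}
 d\log:E_1^\times\otimes_{\mathbb{Z}}k_F\xrightarrow{\ \cong\ }(\Omega^1)^{\rC=1}.
\end{equation}
For a $k_F[\Delta]$-module $M$ we let $M^{(1)}$ denote the direct summand on which each $a\in\Delta$ acts as the scalar $a$. We define the $o$-linear map
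\begin{align*}
 \rho:\rE&\longrightarrow\Omega^1\\
 f&\longmapsto(f[B]-f)\,\mu(P)\,dP .
\end{align*}

\begin{lemma}\label{Cartier}
The image of $\rho$ is contained in $((\Omega^1)^{\rC=1})^{(1)}$.
\end{lemma}
\begin{proof}
The automorphism $s_a$ fixes $f[B]-f$. It multiplies $\mu(P)dP$ by $a$, because $\mu([a](Z))[a]'(Z)=a\mu(Z)$ and because elements of $E$ have zero differential. It remains to prove the invariance under $\rC$. For this we first divide the relation \eqref{f:add} by the derivative of an isogeny, in characteristic zero, and only then specialize.

The Weierstrass polynomial of $[\pi]_{\bG}(Z)/Z$ is irreducible over $\mathrm{Frac}(R)$, since its constant term is not in $\fm_R^2$. So all nonzero $Q\in\bV$ are conjugate over $R$. As $f[oQ]\in R[Q]$, there is a series $x(Z)\in R[[Z]]$ such that
\begin{equation*}
 f[oQ]-f=x(Q)\qquad\text{for all }0\neq Q\in\bV .
\end{equation*}
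Let $Q\in\bV$ lift $P$. Put $D:=\bV_1$, $V:=D+oQ$, $\phi:=\phi_D$, $G':=\bG/D$ and $Y:=\phi(Z)$. The lines in $V$ other than $D$ are the $o(Q+_{\bG}c)$ with $c\in D$. By \eqref{f:trans} the relation \eqref{f:add} therefore reads
\begin{equation}\label{f:before}
 d_D\big(f_{G'}[o\,\phi(Q)]-f(G')\big)=\sum_{c\in D}x(Q+_{\bG}c)=\Tr(x)(\phi(Q)),
\end{equation}
where $\Tr$ is the trace of $S[[Z]]$ over $S[[Y]]$.

Write $\phi(X)-Y=\varepsilon(X,Y)\,m(X)$ with a unit $\varepsilon$ and a monic polynomial $m$ of degree $q$ over $S[[Y]]$. Then $\phi'(Z)=\varepsilon(Z,Y)m'(Z)$. By Euler's formula (\cite{Se} III \S6) the element
\begin{equation*}
 y(Y):=\Tr(x\mu_{\bG}/\phi')
\end{equation*}
is the coefficient of $Z^{q-1}$ in $x\mu_{\bG}/\varepsilon$ with respect to the basis $1,Z,\ldots,Z^{q-1}$. In particular it lies in $S[[Y]]$. On the other hand $\mu_{G'}(\phi)\phi'=d_D\,\mu_{\bG}$, so that $d_D\,y=\mu_{G'}\Tr(x)$. Cancelling $d_D\neq0$ in \eqref{f:before} we obtain the identity
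\begin{equation}\label{f:after}
 \mu_{G'}(\phi(Q))\big(f_{G'}[o\,\phi(Q)]-f(G')\big)=y(\phi(Q))\qquad\text{in }S .
\end{equation}

We now reduce modulo $\fP_{h-1}$. Then $\phi$ becomes $Z^q$, $\varepsilon$ becomes $1$, and $G'$ becomes $G^{(q)}$. Write the reduction of $Zx(Z)\mu_{\bG}(Z)$ as $\sum_{n\geq1}c_nZ^n$ with $c_n\in R_{h-1}$. The reduction of $Yy(Y)$ is $\sum_{n\geq1}c_{qn}Y^n$. Multiplying \eqref{f:after} by $\phi(Q)$ we get
\begin{equation*}
 \Big(\sum_nc_nP^n\Big)^q=\sum_nc_{qn}P^{qn}.
\end{equation*}
Since $\rho(f)=\sum_nc_nP^n\frac{dP}{P}$ and the $c_n$ are $q$th powers in $o_{E_1}$, this says by \eqref{f:Cartier} that $\rC(\rho(f))=\rho(f)$.
\end{proof}

For $k=k_L$ the group $U$ is a compact $\mathbb{Z}_p$-module. We let $X$ be the quotient of $U\otimes_{\mathbb{Z}_p}o$ by the closed $o$-submodule generated by all $(u\circ[a])\otimes1-u\otimes a$ with $u\in U$ and $a\in o^\times$. By \eqref{f:central} the map $e$ induces a continuous $o$-linear map $e:X\to\rE$.

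\begin{theorem}\label{converse}
\begin{itemize}
\item[i.] For $k=\overline{k}_L$ the map $\ell:k((Z))^\times\to\rM$ is surjective.
\item[ii.] For $k=k_L$ and $q>2$ the map $e:X\to\rE$ is an isomorphism.
\end{itemize}
\end{theorem}
\begin{proof}
i. Consider the homomorphism $r:\rM\to(E_1^\Delta)^\times$, $f\mapsto f[B]/f$. By Lemma \ref{values}, $r(\ell(u))$ is the norm of $u_G(P)$ from $E_1$ to $E_1^\Delta$. The norm is surjective for every finite extension of complete discretely valued fields with algebraically closed residue field (\cite{Se} V \S5; in the purely inseparable case it is a power of Frobenius). By \eqref{f:Igusa} the map $r\circ\ell$ is therefore surjective. By Prop.\ \ref{rigidity}.i the kernel of $r$ is $o^\times$. This kernel lies in the image of $\ell$, since $a=\ell([a](Z)/Z)$ by \eqref{f:central}.

ii. By Lemma \ref{Cartier} we have maps
\begin{equation}\label{f:composite}
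 X/\pi X\xrightarrow{\ e\ }\rE/\pi\rE\xrightarrow{\ \rho\ }((\Omega^1)^{\rC=1})^{(1)},
\end{equation}
and the second one is injective by Prop.\ \ref{rigidity}.ii. We claim that the composite is bijective.

For $a\in\Delta$ we have $s_a(d\log u_G(P))=a\,\frac{\partial u_G}{u_G}([a](P))\,\mu(P)dP$. So Lemma \ref{values} gives
\begin{equation*}
 \rho(e(u))=\sum_{a\in\Delta}a^{-1}s_a(d\log u_G(P)).
\end{equation*}
Up to the unit $q-1$ this is the projection of $d\log u_G(P)$ to the summand $(1)$. Since $q>2$, this summand vanishes for any module with trivial $\Delta$-action. In particular $(U\otimes k_F)^{(1)}=(k((Z))^\times\otimes k_F)^{(1)}$. In view of \eqref{f:dlog} the claim is that the map
\begin{equation}\label{f:descent}
 (k((Z))^\times\otimes\mathbb{F}_p)_{1+\pi o}\longrightarrow E_1^\times\otimes\mathbb{F}_p
\end{equation}
induced by \eqref{f:Igusa} becomes bijective after applying $(-\otimes k_F)^{(1)}$.

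The norms $E_n^\times\to E_n^{s\times}$ are bijective and equivariant, so we may replace $E_n$ by $E_n^s$. Put $E_\infty^s:=\bigcup_nE_n^s$. By local class field theory \eqref{f:descent} is Pontrjagin dual to the restriction map
\begin{equation*}
 H^1(E_1^s,\mathbb{F}_p)\longrightarrow H^1(E_\infty^s,\mathbb{F}_p)^{1+\pi o}.
\end{equation*}
Its kernel is $H^1(1+\pi o,\mathbb{F}_p)$ and its cokernel embeds into $H^2(1+\pi o,\mathbb{F}_p)$. As $o^\times$ is abelian, $\Delta$ acts trivially on both. This proves the claim.

It follows that both maps in \eqref{f:composite} are bijective. The modules $X$ and $\rE$ are compact, so $e$ is surjective by Nakayama's lemma. Since $\rE$ is torsion free, the kernel $N$ of $e$ satisfies $N/\pi N=0$. Hence $N=0$.
\end{proof}

\section{Norm-coherent sequences and the reciprocity map}\label{sec:rec}

In this section $k=\overline{k}_L$. We put
\begin{equation*}
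 \rM_L:=\{f\in\rM:\sigma_L(f)\in o^\times f\}.
\end{equation*}
For $x=(x_n)\in\varprojlim_n\Psi_n^\times$ the norm residue symbols $(x_n,L_n/\Psi_n)$ are compatible. They define an element $\rec(x)\in\Gal(L_\infty/\Psi_\infty)$.

We recall two facts about a totally ramified abelian extension $M/K$ of $p$-adic fields.
\begin{itemize}
\item[(a)] The $\Gal(M/K)$-module $\breve M^\times$ is cohomologically trivial (\cite{Se} X \S7). So the norm $\breve M^\times\to\breve K^\times$ is surjective, and its kernel is generated by the elements $s(z)/z$.
\item[(b)] (Dwork; \cite{Se} XIII \S5) Let $y\in\breve M^\times$ have norm $x\in K^\times$, and let $\sigma$ be the Frobenius of $\breve M/M$. If $\sigma(y)/y=\prod_is_i(z_i)/z_i$, then $(x,M/K)=\prod_is_i^{-v(z_i)}$.
\end{itemize}

\begin{theorem}\label{Coleman}
\begin{itemize}
\item[i.] The map
\begin{align*}
 \rM_L/o^\times&\xrightarrow{\ \cong\ }\varprojlim_n\Psi_n^\times\\
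 f&\longmapsto\big(f_{LT}[C_n]/f_{LT}[\pi C_n]\big)_n
\end{align*}
is a $\Gamma_L$-equivariant isomorphism. The weight of $f$ is the valuation of its image.
\item[ii.] If $f$ corresponds to $x$, then $\sigma_L(f)=\chi_{LT}(\rec(x))^{-1}\cdot f$.
\end{itemize}
\end{theorem}
\begin{proof}
We apply Prop.\ \ref{interpolation} to $LT$ over $o_{\breve L}$, with $\varpi=[\pi_L]$ and $P_n=t_n$. Here $LT_{(n)}$ is $LT$ with the embedding $i=\sigma_L^{1-n}$. We obtain an isomorphism
\begin{equation*}
 k((Z))^\times\xrightarrow{\ \cong\ }\varprojlim_n\breve L_n^\times,\qquad u\longmapsto(\mathrm{ev}_n(u))_n,
\end{equation*}
which respects valuations and the actions of $\Gamma_L$ and $\sigma_L$. Each $\mathrm{ev}_n$ is surjective by (a). Let
\begin{equation*}
 \mathcal{N}:k((Z))^\times\longrightarrow\varprojlim_n\breve\Psi_n^\times
\end{equation*}
be the composite with the norm maps. By (a) the maps $\breve L_n^\times\to\breve\Psi_n^\times$ are surjective, and their kernels form a projective system with surjective transition maps. Hence $\mathcal{N}$ is surjective. The conjugates of $t_n$ over $\Psi_n$ are the elements of $C_n\setminus\pi C_n$. So Lemma \ref{values} gives
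\begin{equation}\label{f:N}
 \mathcal{N}(u)_n=\ell(u)_{LT_{(n)}}[C_n]\big/\ell(u)_{LT_{(n)}}[\pi C_n].
\end{equation}
In particular $\mathcal{N}(u)=1$ whenever $\ell(u)\in o^\times$.

Conversely let $\mathcal{N}(w)=1$, and fix $n$. By (a) and the surjectivity of $\mathrm{ev}_n$ we may write
\begin{equation}\label{f:approx}
 w=w_n\prod_i\frac{z_i\circ[a_i]}{z_i}\qquad\text{with }a_i\in o^\times,\ z_i\in k((Z))^\times,\ \mathrm{ev}_n(w_n)=1 .
\end{equation}
Put $c_n:=\prod_ia_i^{v(z_i)}\in o^\times$. Then $\ell(w)=c_n\ell(w_n)$ by \eqref{f:central}. By the last assertion of Prop.\ \ref{interpolation} the $w_n$ tend to $1$, and hence so do the $\ell(w_n)$. As $o^\times$ is compact we conclude that
\begin{equation}\label{f:limit}
 \ell(w)=\lim_nc_n\in o^\times .
\end{equation}

So $\ker(\mathcal{N})=\ell^{-1}(o^\times)$. By Thm.\ \ref{converse}.i the map $\mathcal{N}$ induces an isomorphism
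\begin{equation}\label{f:geometric}
 \rM/o^\times\xrightarrow{\ \cong\ }\varprojlim_n\breve\Psi_n^\times ,
\end{equation}
which is equivariant for $\Gamma_L$ and $\sigma_L$ and takes weights to valuations. We pass to $\sigma_L$-invariants. The values of $f$ on $LT_{(n)}$ and its quotients are the values of $\sigma_L^{1-n}(f)$ on $LT$ and its quotients. For $f\in\rM_L$ we may therefore replace $LT_{(n)}$ by $LT$ in the ratio \eqref{f:N}. This proves i.

For ii.\ write $f=\ell(u)$ and apply \eqref{f:approx} to $w:=\sigma_L(u)/u$. By (b) with $y=\mathrm{ev}_n(u)$, the symbol $(x_n,L_n/\Psi_n)$ is the restriction of $s_{c_n}^{-1}$. Hence \eqref{f:limit} gives $\chi_{LT}(\rec(x))^{-1}=\lim_nc_n=\ell(w)=\sigma_L(f)/f$.
\end{proof}

Over $\overline{k}_L$ there is only one formal $o$-module of height $h$ up to isomorphism. So the left hand side of \eqref{f:geometric} depends only on $F$ and $h$. A single group of forms thus serves all extensions $L/F$ of degree $h$, and $L$ only selects the points at which the forms are evaluated.

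\section{Iwasawa cohomology}\label{sec:Iw}

In this section $k=k_L$ and $q>2$. We put
\begin{equation*}
 H^1_{Iw}(\Psi_\infty,T^*(1)):=\varprojlim_nH^1(\Psi_n,T^*(1)),
\end{equation*}
the limit being formed with respect to corestriction. The twisted Kummer map for $L_\infty$ (\cite{SV} \S6), followed by corestriction, is a map
\begin{equation*}
 \kappa:U\otimes_{\mathbb{Z}_p}T^*\longrightarrow H^1_{Iw}(\Psi_\infty,T^*(1)).
\end{equation*}
For $f\in\rE$ we define
\begin{equation*}
 \delta_n(f):=\pi_L^{-n}\big(f_{LT}[C_n]-f_{LT}[\pi C_n]\big)\in\Psi_n .
\end{equation*}

We use Wiles's reciprocity law in the following form (\cite{Wi}; \cite{dS} I.4). Let $u\in U$, let $y$ be a point of $LT$ over $L_n$, and let $(y_m)_m$ be a compatible system of $\pi_L^m$-division points of $y$. Let $\rec_{L_\infty}(u)\in G_{L_\infty}^{ab}$ be the limit of the norm residue symbols of the components of $u$. Then
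\begin{equation}\label{f:Wiles}
 \big(\rec_{L_\infty}(u)(y_m)-_{LT}y_m\big)_m=\pi_L^{-n}\Tr_{L_n/L}\Big(\log_{LT}(y)\frac{\partial u_{LT}}{u_{LT}}(t_n)\Big)\cdot t\qquad\text{in }T .
\end{equation}

\begin{theorem}\label{Iwasawa}
\begin{itemize}
\item[i.] There is a unique isomorphism of $o_L[[\Gamma_L]]$-modules
\begin{equation*}
 H^1_{Iw}(\Psi_\infty,T^*(1))\xrightarrow{\ \cong\ }\rE\otimes_oT^*
\end{equation*}
which sends $\kappa(u\otimes\lambda)$ to $e(u)\otimes\lambda$.
\item[ii.] For $f\in\rE$ and $y\in LT(\Psi_n)$ the element
\begin{equation*}
 \langle f,y\rangle:=\Tr_{\Psi_n/L}\big(\log_{LT}(y)\,\delta_n(f)\big)
\end{equation*}
lies in $o_L$ and does not depend on $n$. The resulting map
\begin{equation*}
 \rE\otimes_oo_L\longrightarrow\Hom_{o_L}(LT(\Psi_\infty),o_L)
\end{equation*}
is an isomorphism.
\end{itemize}
\end{theorem}
\begin{proof}
i. Put $M:=T\otimes_{o_L}L/o_L$. By local Tate duality (\cite{SV} Prop.\ 5.7) the left hand side is the Pontrjagin dual of $H^1(\Psi_\infty,M)$. The subgroup $\Delta$ has order prime to $p$ and no nonzero fixed points in $M$. Hence $H^i(o^\times,M)=0$ for all $i$, and restriction is an isomorphism
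\begin{equation*}
 H^1(\Psi_\infty,M)\xrightarrow{\ \cong\ }\Hom^{cont}(G_{L_\infty},M)^{o^\times}.
\end{equation*}
By local class field theory the maximal abelian pro-$p$ quotient of $G_{L_\infty}$ is an extension of the trivial $\Gamma_L$-module $\mathbb{Z}_p$ by $U$. So the right hand side is equal to $\Hom^{cont}(U,M)^{o^\times}$, whose dual is
\begin{equation*}
 (U\otimes_{\mathbb{Z}_p}T^*)_{o^\times}=X\otimes_oT^*.
\end{equation*}
Up to sign, the resulting isomorphism $X\otimes_oT^*\cong H^1_{Iw}(\Psi_\infty,T^*(1))$ is induced by $\kappa$ (\cite{NSW} Cor.\ 7.2.13). Now apply Thm.\ \ref{converse}.ii.

ii. The field $\Psi_\infty$ is an infinitely ramified $p$-adic Lie extension of $L$ and hence is deeply ramified. By \cite{CG} Thm.\ 2.13 and Cor.\ 3.2 the group $H^1(\Psi_\infty,LT(\overline{L}))$ therefore vanishes. So the Kummer map $LT(\Psi_\infty)\otimes_{o_L}L/o_L\to H^1(\Psi_\infty,M)$ is bijective. Dualizing and using the proof of i.\ we obtain an isomorphism
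\begin{equation*}
 \rE\otimes_oT^*\cong X\otimes_oT^*\xrightarrow{\ \cong\ }\Hom_{o_L}(LT(\Psi_\infty),o_L).
\end{equation*}
The image of $e(u)\otimes t^*$ sends $y$ to the value of $t^*$ on the left hand side of \eqref{f:Wiles}. By Lemma \ref{values} we have
\begin{equation}\label{f:delta}
 \pi_L^{-n}\Tr_{L_n/\Psi_n}\Big(\frac{\partial u_{LT}}{u_{LT}}(t_n)\Big)=\delta_n(e(u)).
\end{equation}
Hence this value is $\langle e(u),y\rangle$. Since the $e(u)$ generate $\rE$ over $o$, all assertions follow.
\end{proof}

\section{Rubin's conjecture revisited}\label{sec:Rubin}

Let $p$ be odd, $F=\mathbb{Q}_p$, $L=\mathbb{Q}_{p^2}$, $\pi_L=-p$ and $k=k_L$. Then $W=o_L$, and we write $\sigma$ for its nontrivial automorphism. We abbreviate $\mathcal{H}:=H^1_{Iw}(\Psi_\infty,T^*(1))=\rE\otimes_{\mathbb{Z}_p}T^*$. Let $\chi$ be a character of finite order of $\Gal(\Psi_\infty/L)$, and let $n\geq1$ be such that $\chi$ factors through $\Gal(\Psi_n/L)$. We define the $o_L$-linear map $\delta_\chi$ on $\mathcal{H}$ by
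\begin{equation*}
 \delta_\chi(f\otimes t^*):=\sum_{\gamma\in\Gal(\Psi_n/L)}\chi(\gamma)\gamma(\delta_n(f)).
\end{equation*}
By Thm.\ \ref{Iwasawa}.ii the $\delta_n$ are compatible with traces, so $\delta_\chi$ does not depend on $n$. By \eqref{f:delta} it is the twisted Coates-Wiles homomorphism of \cite{Ru}. Let $\mathcal{H}^+$, resp.\ $\mathcal{H}^-$, be the common kernel of those $\delta_\chi$ for which the conductor of $\chi$ is an odd, resp.\ even, power of $p$. Rubin's conjecture (\cite{Ru} Conj.\ 2.2) is the part of the following statement which is fixed by the torsion subgroup of $\Gal(\Psi_\infty/L)$.

\begin{corollary}\label{Rubin}
$\mathcal{H}=\mathcal{H}^+\oplus\mathcal{H}^-$.
\end{corollary}
\begin{proof}
The endomorphism $[-p]$ of $H$ is the $p^2$-Frobenius. Hence $[-p]:\bG\to\bG$ is a compatible isogeny with kernel $\bV$, and $f[\bV]=-pf$ for every form $f$ of weight one. The relation \eqref{f:add} therefore reads
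\begin{equation}\label{f:T}
 \sum_{C\subset\bV}f[C]=0 .
\end{equation}
For $b\in W$ and $|C|=p^n$ we have $(bf)[C]=\sigma^n(b)f[C]$. So in this case $\rE$ is a $W$-submodule of $R$. Consequently $\mathcal{H}$ is a module over $W\otimes_{\mathbb{Z}_p}o_L=o_L\times o_L$. It decomposes as $\mathcal{H}=\mathcal{H}_0\oplus\mathcal{H}_1$, where $b\otimes1$ acts on $\mathcal{H}_i$ as $1\otimes\sigma^i(b)$.

Let $\chi$ have conductor $p^n$. If $n\geq1$, then $f[pC_n]\in\Psi_{n-1}$ (with $\Psi_0:=L$), and hence
\begin{equation*}
 \delta_\chi(f\otimes t^*)=(-p)^{-n}\sum_\gamma\chi(\gamma)\gamma(f[C_n]).
\end{equation*}
If $n=0$, then \eqref{f:T} gives $\delta_\chi(f\otimes t^*)=\frac{p+1}{p}f(LT)$. In both cases $\delta_\chi((b\otimes1)z)=\sigma^n(b)\delta_\chi(z)$. It follows that $\mathcal{H}_0\subseteq\mathcal{H}^+$ and $\mathcal{H}_1\subseteq\mathcal{H}^-$. Finally an element of $\mathcal{H}^+\cap\mathcal{H}^-$ is killed by all $\delta_n$, and so is zero by Thm.\ \ref{Iwasawa}.ii.
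\end{proof}

Rubin's two signs are thus the two embeddings of the ring of constants of the Lubin-Tate space into $o_L$.

\end{document}
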